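# The Palis conjecture for affine Cantor sets, and intervals in generic sets of subsums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for an open and dense set of pairs of affine Cantor sets with $\dim K+\dim K'>1$, of any fixed combinatorial types, $K+tK'$ contains an interval for every $t\ne0$. This settles the generic Palis conjecture in the affine case. We also prove that an open and dense set of self-similar systems on the line with similarity dimension greater than one have attractors with nonempty interior. As a further consequence of the method, we determine the topological type of the set of subsums of a generic multigeometric series $(k_1,\dots,k_m;1/b)$, for every integer $b\neq2^m$.

## 1. Introduction

Pratsiovytyi, Vynnyshyn and Vynnyshyn [PVV] construct a finite graph that decides whether the set of subsums of a given multigeometric series with integer data contains an interval. The size of the graph grows with the data, and the criterion does not say what the answer usually is. There is an obvious obstruction to containing an interval: the expected dimension may be less than one. We show that generically this is the only obstruction, both for these sets and in two classical problems.

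Throughout, $\dim$ is Hausdorff dimension and intervals are nondegenerate.

### 1.1. Results

We use the standard notion of an affine Cantor set [PT]. A *type* consists of an integer $k\ge2$, signs $\sigma_1,\dots,\sigma_k$, and indices $1\le\alpha_i\le\beta_i\le k$. We require that the graph with an edge $i\to j$ whenever $\alpha_i\le j\le\beta_i$ be strongly connected and aperiodic.

Take disjoint compact intervals $I_1<\dots<I_k$. Let $J_i$ be the convex hull of $I_{\alpha_i}\cup I_{\beta_i}$, and assume that $r_i=|I_i|/|J_i|<1$. Let $\phi_i:J_i\to I_i$ be the affine bijection with orientation $\sigma_i$. There are unique nonempty compact sets $K_i\subset I_i$ with $K_i=\phi_i(\bigcup_{i\to j}K_j)$. Their union $K$ is an *affine Cantor set*.

The endpoints of the $I_i$ identify the affine Cantor sets of a given type with an open subset of $\mathbb R^{2k}$. The complete graph gives the usual self-similar Cantor sets with $k$ maps.

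**Theorem A.** *Fix two types. Among the pairs $(K,K')$ of these types with $\dim K+\dim K'>1$, there is an open and dense set of pairs such that, for every $t\neq0$:*

1. *$K+tK'$ contains an interval, which is also contained in $\tilde K+\tilde t\tilde K'$ for all $(\tilde K,\tilde K',\tilde t)$ close enough to $(K,K',t)$;*
2. *$K+tK'$ is the closure of its interior, and its boundary has dimension less than one.*

If $\dim K+\dim K'<1$, then $K+tK'$ has measure zero. The pairs with $\dim K+\dim K'=1$ form a closed nowhere dense set. So for an open and dense set of pairs, $K-K'$ either has measure zero or contains an interval, as Palis conjectured. Some pairs must be excluded from Theorem A. For example, if $K$ consists of the numbers in $[0,1]$ with digits $0,1,2$ in base 7, then $2\dim K>1$ but $K+K$ has measure zero.

**Theorem B.** *Fix $k\ge2$. Among the systems $(x\mapsto r_ix+a_i)_{i=1}^k$ with $0<|r_i|<1$ and $\sum|r_i|>1$, there is an open and dense set whose attractors contain an interval.*

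In the next result the contraction ratio is not perturbed.

**Theorem C.** *Let $b\ge2$ be an integer and $D\subset\mathbb Q^n$ a finite set. Suppose that $X=\{\sum_{i\ge1}d_ib^{-i}:d_i\in D\}$ has $\dim X>1$. Then $\langle v,X\rangle$ contains an interval for an open and dense set of $v\in\mathbb R^n$.*

For $\mathbf k\in(0,\infty)^m$, let $E(\mathbf k;1/b)$ be the set of subsums of the series with terms $k_ib^{-n}$, where $1\le i\le m$ and $n\geq1$. Multiply each $k_i$ by an integer power of $b$ and reorder, to obtain numbers $\hat k_1\ge\dots\ge\hat k_m>\hat k_1/b$.

**Corollary D.** *Let $b\ge2$ be an integer with $b\ne2^m$. For an open and dense set of $\mathbf k\in(0,\infty)^m$, the set $E(\mathbf k;1/b)$ is:*

- *a Cantor set, if $2^m<b$;*
- *a Cantorval, if $2^m>b$ and*
$$\hat k_i>\hat k_{i+1}+\dots+\hat k_m+\frac{\hat k_1+\dots+\hat k_m}{b-1}\quad\text{for some }i;\tag{1}$$
- *a finite union of intervals, if $2^m>b$ and (1) fails.*

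The open set can be taken invariant under scaling. It therefore contains integer vectors, the case studied in [PVV], in a dense set of directions. The Cantorval case occurs whenever $m+1<b<2^m$. The critical case $b=2^m$ is a tiling problem; see [GP].

### 1.2. Previous work

**Sums of Cantor sets.** Moreira and Yoccoz [MY] proved the conjecture of Palis [Pa, PT] for generic *nonlinear* regular Cantor sets. The affine case is recorded as open in [PSh, GN, T2].

In the affine case, positive Lebesgue measure for typical parameters is due to Solomyak [So], Peres and Solomyak [PSo], and Gorodetski and Northrup [GN]. Intervals were known under thickness conditions and for special families; see [PT, Po].

The strongest general result on intervals is Takahashi's [T1, T2]. He creates an interval by replacing the defining system with a high iterate and perturbing its maps independently. The number of maps tends to infinity as the perturbation shrinks, and he describes the result as a weaker form of the conjecture. In Theorem A the types are fixed, and each set may be defined by just two maps.

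**Self-similar sets and projections.** The general Fourier method gives interior only above dimension two. Sets of dimension greater than two project onto sets with interior in almost every direction [PSc]. If $|r_i|<1/2$ and $\sum r_i^2>1$, the attractor has interior for almost all translations [FF]. The threshold one was known for randomly perturbed constructions [DSSS]. Theorems B and C reach this sharp threshold for deterministic sets, in the topological sense.

**Sets of subsums.** For multigeometric series, [BBFS] gives sufficient conditions for an interval, and positive measure for almost every ratio in a certain range. See [GP] for a survey.

Our theorems concern open dense sets, as does [MY]. We do not prove that these sets have full Lebesgue measure. We also do not decide whether *every* self-similar set of positive measure has interior.

### 1.3. Method

Everything is deduced from a theorem on projections of planar sets with an integer base (Theorem 2.1). We choose a rational direction, so that the expanding maps send arithmetic progressions to arithmetic progressions. We then run a density increment argument, in the spirit of Roth's theorem, on the successive images of a subset of a progression.

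The density can decrease only by a tiny amount. If it fails to increase, we show that the image is almost periodic. It is then almost full on a short progression, and a later image is almost full globally. This produces a recurrent compact set in the sense of [MY].

We also borrow Kaufman's Fourier proof of the projection theorem, a Fourier estimate of the kind used in [CDG], and the passage to homogeneous subsystems from [PSh].

## 2. The key theorem

Fix an integer $b\ge2$ and a finite set $D\subset\mathbb Q^2$. For a word $w=d_1\cdots d_n$ over $D$, put $[w]=\sum_ib^{n-i}d_i$. Call $D$ *free* if distinct words of equal length have distinct values $[w]$.

Given $v\in\mathbb R^2$, define for $x\in\mathbb R$ and $S\subset\mathbb R$
$$T_wx=b^{|w|}x-\langle v,[w]\rangle,\qquad T^nS=\bigcup_{|w|=n}T_wS.$$
Then $T_{ww'}=T_{w'}\circ T_w$ and $T^n(S+u)=T^nS+b^nu$.

**Theorem 2.1.** *Let $D$ be free, with $N=|D|>b$. Let finitely many pairs $(\kappa_i,e_i)\in\mathbb Q_{>0}\times\mathbb R^2$ be given. For a dense set of $v\in\mathbb R^2$ there is a nonempty compact set $R\subset\mathbb R$ with the following property. For every $x\in R$ and every $i$, some nonempty word $w$ satisfies*
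$$\kappa_iT_wx-\langle v,e_i\rangle\in\operatorname{int}R.$$

Theorems B and C use only the pair $(\kappa,e)=(1,0)$. The proof of Theorem 2.1 occupies Sections 2–5.

### 2.1. Normalization and the reference measure

Translating $D$ conjugates the maps $T_w$ by a translation, and affects the statement only by changing the $e_i$. So assume $0\in D$.

The group generated by $D$ has rank two. Otherwise the $N^n$ words of length $n$ would have only $O(b^n)$ values. After a linear change of coordinates, we may thus assume that **$0\in D$ and $D$ generates $\mathbb Z^2$**.

Put $s=\log N/\log b\in(1,2]$ and $\gamma=(s-1)/4$. Let $\tilde\mu$ be the law of $\sum d_ib^{-i}$, with independent uniform digits. The values $[w]$ are distinct lattice points, so a ball of radius $b^{-n}$ has $\tilde\mu$-measure $O(N^{-n})$. Hence $\tilde\mu$ has finite $(1+2\gamma)$-energy, that is,
$$\int|\widehat{\tilde\mu}(\zeta)|^2|\zeta|^{2\gamma-1}\,d\zeta<\infty$$
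(see [Ma, Chapter 12]). By polar coordinates, for almost every $v^*\ne0$ the image $\mu$ of $\tilde\mu$ under $\langle v^*,\cdot\rangle$ satisfies $\int|\hat\mu(\theta)|^2|\theta|^{2\gamma}d\theta<\infty$.

**Fix such a $v^*$.** It suffices to find suitable $v$ arbitrarily close to it. In Sections 2–5, constants depend only on $b$, $D$, $v^*$ and the pairs $(\kappa_i,e_i)$.

By Plancherel's theorem, $\mu$ has a compactly supported density $f\in L^2$ with $\|f(\cdot+u)-f\|_2=O(|u|^\gamma)$. By Cauchy–Schwarz, for all Borel sets $E$ and all $u\in\mathbb R$,
$$|\mu(E+u)-\mu(E)|=O(|u|^\gamma),\qquad \mu(E)=O(\operatorname{Leb}(E)^{1/2}).\tag{2}$$

Write $T_w^*$ for the maps defined by $v^*$. Self-similarity gives
$$\mu(E)=\mathbb E_d\,\mu(T_d^*E).\tag{3}$$
Expectations over digits or words are always uniform.

### 2.2. Grids

A *grid of step $\delta>0$* is a set $\Lambda=y+\delta\mathbb Z$. It carries the finitely supported probability measure
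$$\mu_\Lambda(S)=\mu\big((S\cap\Lambda)+[0,\delta)\big),\qquad S\subset\mathbb R.$$

**Lemma 2.2.** *The following hold uniformly in $S$, $v$ and the grid $\Lambda$ of step $\delta$.*

- **(G1)** $\mu_{\Lambda+u}(S+u)=\mu_\Lambda(S)+O(|u|^\gamma)$.
- **(G2)** *If $\Lambda_1,\dots,\Lambda_q$ are the subgrids of $\Lambda$ of step $q\delta$, then* $\frac1q\sum_i\mu_{\Lambda_i}(S)=\mu_\Lambda(S)+O((q\delta)^\gamma)$.
- **(G3)** $\mathbb E_{|w|=n}\,\mu_{T_w\Lambda}(T_wS)=\mu_\Lambda(S)+O(n|v-v^*|^\gamma)$.

*Proof.* Let $E=(S\cap\Lambda)+[0,\delta)$. The three left-hand sides are
$$\mu(E+u),\qquad \frac1q\sum_{i=0}^{q-1}\mu(E+i\delta),\qquad \mathbb E_{|w|=n}\,\mu(T_wE).$$
So (G1) and (G2) follow from (2). The maps $T_d$ and $T_d^*$ differ by a constant of size $O(|v-v^*|)$, so (G3) follows by applying (2) and (3) $n$ times. ∎

Once a step $\delta$ has been chosen, put
$$\operatorname{dens}(S)=\sup\{\mu_\Lambda(S):\Lambda\text{ a grid of step }\delta\}.$$
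This set function is monotone and subadditive. The heart of the paper is the following statement.

**Proposition 2.3.** *For every $\varepsilon\in(0,1/4)$ there exist $v$ with $|v-v^*|<\varepsilon$ and $\delta\in(0,\varepsilon)$ such that, for every $S\subset\mathbb R$,*
$$\operatorname{dens}(S)\ge\varepsilon\quad\Longrightarrow\quad\operatorname{dens}(T^nS)>1-\varepsilon\ \text{ for some }n\ge1.$$

## 3. Choosing the direction

Let $\ell$ be a sufficiently large integer, depending on $\varepsilon$. Set
$$j=\ell^2,\quad m=\ell^3,\quad L_1=\ell^7,\quad L_2=\ell^8,\quad Q=\ell^9,\quad \eta=b^{-\gamma\ell/2}.$$
Any fixed power of $\ell$ times $\eta$ tends to zero as $\ell\to\infty$.

Call $(q,L)$ *admissible* if $L\in\{L_1,L_2\}$, $q\le b^{2L/\ell}$, and $q=hb^a$ for some integers $1\le h\le b^{2j}$ and $a\ge0$.

**Lemma 3.1.** *There are $V\in\mathbb Z^2$ and $\tau>0$ such that $v=\tau V$ and the integers $Z(w)=\langle V,[w]\rangle$ have the following properties.*

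*(a) $|v-v^*|=O(b^{-\ell})$, and $b^{-2Q}\le\tau=O(b^{-Q})$.*

*(b) At least half of the words $w$ of length $j$ have a partner $w'$ of length $j$ with $0<|Z(w)-Z(w')|\le b^{2j}$.*

*(c) Let $(q,L)$ be admissible. Let $w\in D^L$ and $U\in\mathbb Z/qb^L\mathbb Z$ be uniform and independent. Then the laws of $Z(w)$ and $Z(w)+b^mU$ modulo $qb^L$ are at $\ell^1$-distance at most $b^{-\ell}$.*

*Proof.* Write a lattice point nearest to $b^\ell v^*$ as $gv_0$, with $g\in\mathbb N$ and $v_0$ primitive. Complete $v_0$ to a basis $v_0,v_1$ of $\mathbb Z^2$ with $|v_1|\le2|v_0|$. For an integer $M\in[b^Q,2b^Q)$, to be chosen below, put
$$V=Mv_0+v_1,\qquad \tau=\frac{g}{Mb^\ell}.$$
Then $V$ is primitive. Since $g|v_0|=O(b^\ell)$, we have $v=b^{-\ell}gv_0+O(1/M)$, and (a) follows.

*Proof of (b).* On words of length $j$, the integer $\langle v_0,[w]\rangle$ takes $O(b^{j+\ell})$ values. This is less than $N^j/2$. So at least half of the words $w$ share their value with another word $w'$. For such a pair,
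$$Z(w)-Z(w')=\langle v_1,[w]-[w']\rangle.$$
This is nonzero because $[w]\ne[w']$ and $v_0,v_1$ are independent. Its absolute value is $O(b^{j+\ell})$, hence at most $b^{2j}$.

*Proof of (c).* Put
$$\Phi_L(\zeta)=\mathbb E_{|w|=L}\,e^{2\pi \mathrm i\langle\zeta,[w]\rangle}=\prod_{i=0}^{L-1}\Phi_1(b^i\zeta),\qquad \Sigma_L(r)=\sum_{a\in(\mathbb Z/r\mathbb Z)^\times}|\Phi_L(aV/r)|^2.$$
Adding $b^mU$ preserves the Fourier coefficients at characters of order dividing $b^m$, and kills all the others. By Cauchy–Schwarz and Parseval, the square of the distance in (c) is at most the sum of $\Sigma_L(r)$ over $r\mid qb^L$ with $r\nmid b^m$.

Let $\mathcal M$ be the set of products $r_1r_2$, where $1\le r_1\le b^{2j}$ and $r_2$ divides a power of $b$. It is enough to choose $M$ so that
$$\sum_{L\in\{L_1,L_2\}}\ \sum_{\substack{r\in\mathcal M,\ r\nmid b^m\\ r\le b^{L(1+2/\ell)}}}\Sigma_L(r)\le b^{-2\ell}.\tag{4}$$

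*Terms with $r\le2^m$.* Such an $r$ divides no power of $b$, since otherwise it would divide $b^m$. Let $\zeta=aV/r$, and write $\|\cdot\|$ for the sup-norm distance to $\mathbb Z^2$. As $V$ is primitive, $\|b^i\zeta\|\ge2^{-m}$ for all $i\ge0$.

If $\|\xi\|<1/(2b)$, then $\|b\xi\|=b\|\xi\|$. So among any $m$ consecutive values of $i$, one has $\|b^i\zeta\|\ge1/(2b)$. Since $0\in D$ and $D$ generates $\mathbb Z^2$, there is $c>0$ with $|\Phi_1(\xi)|\le1-c$ whenever $\|\xi\|\ge1/(2b)$. Hence $|\Phi_L(\zeta)|\le(1-c)^{\ell^4}$. For every $M$, these terms contribute at most $2\cdot4^{\ell^3}(1-c)^{\ell^4}$ to (4).

*Terms with $r>2^m$.* Choose $M$ uniformly at random. Since $r\le b^Q$, each residue of $M$ modulo $r$ has probability at most $2/r$. The map $(a,M)\mapsto aMv_0+av_1$ is injective from $(\mathbb Z/r\mathbb Z)^\times\times\mathbb Z/r\mathbb Z$ to $(\mathbb Z/r\mathbb Z)^2$. Therefore
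$$\mathbb E_M\Sigma_L(r)\le\frac2r\sum_{z\in(\mathbb Z/r\mathbb Z)^2}|\Phi_L(z/r)|^2=2r\,\mathbb P\big([w]\equiv[w']\bmod r\big),$$
where $w,w'\in D^L$ are independent.

Let $n\le L$ be maximal such that the values of words of length $n$ differ by less than $r$ in each coordinate. By freeness these values are distinct modulo $r$. Conditioning on $w'$ and on all but the last $n$ letters of $w$ shows that the probability above is at most $N^{-n}$.

Either $n=L$ or $r=O(b^n)$. Thus
$$N^{-n}=O(r^{-s})+b^{-sL}=O(r^{-1-2\gamma}),$$
where we used $r\le b^{L(1+2/\ell)}$ and $(1+2\gamma)(1+2/\ell)\le s$. So $\mathbb E_M\Sigma_L(r)=O(r^{-2\gamma})$. Moreover,
$$\sum_{r\in\mathcal M,\ r>2^m}r^{-2\gamma}\le2^{-\gamma m}\,b^{2j}\prod_{p\mid b,\ p\text{ prime}}(1-p^{-\gamma})^{-1}.$$
For some $M$, these terms therefore contribute $O(2^{-\gamma\ell^3}b^{2\ell^2})$. This proves (4) for large $\ell$. ∎

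## 4. The density increment

Fix $v,\tau,Z$ from Lemma 3.1, and put $\delta=b^m\tau$. Then $T_wx=b^{|w|}x-\tau Z(w)$. For large $\ell$ we have $|v-v^*|<\varepsilon$ and $\delta<\varepsilon$.

For $y\in\mathbb R$, define the probability measure
$$\nu_y=\mathbb E_w\ \mu_{\,y-\tau Z(w)+\delta\mathbb Z}.$$
Here $w$ has any fixed length at least $m$. The length does not matter, since $Z(w)\bmod b^m$ depends only on the last $m$ letters.

The measure $\nu_y$ is supported on $y+\tau\mathbb Z$ and depends only on $y\bmod\delta$. It satisfies $\nu_y(S)\le\operatorname{dens}(S)$. By (G1),
$$\nu_y(S+u)=\nu_y(S)+O(|u|^\gamma)\qquad\text{for }u\in\delta\mathbb Z.\tag{5}$$

**Lemma 4.1.** *Let $S\subset\mathbb R$ and $y\in\mathbb R$.*

*(i) If $(q,L)$ is admissible and $\Lambda\subset y+\tau\mathbb Z$ is a grid of step $q\tau$, then*
$$\nu_{b^Ly}(T^LS)\ge\mu_\Lambda(S)-\eta.$$

*(ii) $\nu_{by}(T^1S)\ge\nu_y(S)-\eta$.*

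*Proof.* (i) Changing $y$ by a multiple of $\tau$ does not change $b^Ly\bmod\delta$. So assume $\Lambda=y+q\tau\mathbb Z$. By (G3),
$$\mu_\Lambda(S)\le\mathbb E_{|w|=L}\,\mu_{T_w\Lambda}(T^LS)+O(Lb^{-\gamma\ell}).$$
The grid $T_w\Lambda=b^Ly-\tau Z(w)+qb^L\tau\mathbb Z$ depends only on $Z(w)\bmod qb^L$. By Lemma 3.1(c), we may replace $Z(w)$ by $Z(w)+b^mU$ at a cost of $b^{-\ell}$.

As $U$ varies, the resulting grid runs uniformly over the subgrids of step $qb^L\tau$ of $b^Ly-\tau Z(w)+\delta\mathbb Z$. By (G2), the expectation becomes $\nu_{b^Ly}(T^LS)+O((qb^L\tau)^\gamma)$. Since $qb^L\tau=O(b^{2L_2-Q})$, the total error is at most $\eta$.

(ii) Represent $\nu_y$ using words $w$ of length $L_1-1$. For $d\in D$,
$$T_d(y-\tau Z(w)+\delta\mathbb Z)=by-\tau Z(wd)+b\delta\mathbb Z.$$
This grid depends only on $Z(wd)\bmod b^{m+1}$. Now apply (G3) with $n=1$, then Lemma 3.1(c) with $(q,L)=(1,L_1)$, and then (G2), exactly as in (i). ∎

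**Lemma 4.2.** *If $\nu_y(S)\ge\varepsilon/2$, then*
$$\nu_{b^{3Q}y}(T^{3Q}S)\ge\nu_y(S)+\eta\qquad\text{or}\qquad\operatorname{dens}(T^{3Q+\ell+L_2}S)>1-\varepsilon.$$

*Proof.* Write $a=\nu_y(S)$, $S_n=T^nS$, $A=S_{3Q}$ and $\nu=\nu_{b^{3Q}y}$. Suppose that $\nu(A)<a+\eta$. By Lemma 4.1(ii),
$$\nu_{b^ny}(S_n)\ge a-n\eta.\tag{6}$$
In particular, $\nu(A)\ge\varepsilon/4$. Define
$$\Delta(u)=\nu\{x\in A:x+u\notin A\}.$$

**Step 1: there is an integer $h$ with $0<|h|\le b^{2j}$ and**
$$\sum_{i=L_1}^{2Q}\Delta(b^i\tau h)=O(Q^2\eta).\tag{7}$$

For each word $w$ of length $j$, choose a partner $w'$ as in Lemma 3.1(b) if there is one. Otherwise take $w'=w$. Put $h(w)=Z(w)-Z(w')$, so that $T_{w'}x=T_wx+\tau h(w)$.

Fix $i\in[L_1,2Q]$, and put $n=3Q-i-j$ and $A_w=T^i(T_wS_n)$. Both $A_w$ and $A_w+b^i\tau h(w)=T^i(T_{w'}S_n)$ are contained in $A$. Hence
$$\Delta(b^i\tau h(w))\le\nu(A)-\nu(A_w).\tag{8}$$

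Let $\Lambda$ be any of the grids in the average defining $\nu_{b^ny}$. Then $T_w\Lambda\subset b^{n+j}y+\tau\mathbb Z$ has step $b^{m+j}\tau$, and $(b^{m+j},L_1)$ is admissible. Apply Lemma 4.1(i) once, and then Lemma 4.1(ii) $i-L_1$ times. This gives
$$\nu(A_w)\ge\mu_{T_w\Lambda}(T_wS_n)-i\eta.$$
Average over $w$ and $\Lambda$, and use (G3) and (6):
$$\mathbb E_w\,\nu(A_w)\ge\nu_{b^ny}(S_n)-(i+1)\eta\ge a-3Q\eta.$$
By (8), $\mathbb E_w\Delta(b^i\tau h(w))\le(3Q+1)\eta$. Now sum over $i$. At least half of the words have $h(w)\ne0$, so one of them gives (7).

**Step 2: $A$ is almost periodic.** We first fix a constant. If $\nu(\{x\})>0$, then $x$ is within $\delta$ of a point $\sum_i\langle v^*,d_i\rangle b^{-i}$ of $\operatorname{supp}\mu$. For $w=d_1\cdots d_\ell$, Lemma 3.1(a) then gives
$$|T_wx|\le C_1,\tag{9}$$
with $C_1$ independent of $\ell$. Enlarge $C_1$ so that $\operatorname{supp}\mu\subset[1-C_1,C_1]$. Put
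$$p=|h|b^{L_1}\tau\in\delta\mathbb Z,\qquad P=p\mathbb Z\cap[-2C_1b^{-\ell},2C_1b^{-\ell}].$$

For $u,u'\in\delta\mathbb Z$ we have
$$\Delta(u+u')\le\Delta(u)+\Delta(u')+O(|u|^\gamma),\qquad\Delta(-u)=\Delta(u)+O(|u|^\gamma).\tag{10}$$
For the first relation, suppose $x\in A$ and $x+u+u'\notin A$. Then either $x+u\notin A$, or $x+u$ belongs to the set measured by $\Delta(u')$; now use (5). The second relation follows from (5) and the identity $A\cap(A+u)=(A\cap(A-u))+u$.

Let $u\in P$, and expand $|u|/p$ in base $b$. This writes $u$ as a sum of terms $\pm b^i\tau h$ with $i\geq L_1$, each of absolute value at most $2C_1b^{-\ell}$. Each $i$ occurs fewer than $b$ times, and $i\le2Q$ because $\tau\ge b^{-2Q}$. By (7) and (10),
$$\Delta(u)=O(Q^2\eta)\qquad\text{for all }u\in P.\tag{11}$$

**Step 3: magnification.** Average (11) over $u\in P$. Since $\nu(A)\ge\varepsilon/4$, there is $x\in A$ with $\nu(\{x\})>0$ and
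$$\#\{u\in P:x+u\notin A\}=O(Q^2\eta/\varepsilon)\,|P|.$$
Take $w$ as in (9), and let $\Lambda=T_w(x+p\mathbb Z)$. Its step $b^\ell p$ is less than 1. So $\mu_\Lambda$ is supported on $\Lambda\cap[-C_1,C_1]$, which is contained in $T_w(x+P)$.

We have $|P|\,b^\ell p=O(1)$. Thus the intervals $[z,z+b^\ell p)$ with $z\in T_w(x+P)\setminus T_wA$ have total length $O(Q^2\eta/\varepsilon)$. By (2),
$$\mu_\Lambda(T_wA)\ge1-O\big(Q\sqrt{\eta/\varepsilon}\big).$$

The step of $\Lambda$ is $q\tau$ with $q=|h|b^{L_1+\ell}$, and $(q,L_2)$ is admissible. Lemma 4.1(i) gives
$$\operatorname{dens}(T^{3Q+\ell+L_2}S)\ge1-O\big(Q\sqrt{\eta/\varepsilon}\big)-\eta.$$
This exceeds $1-\varepsilon$ for large $\ell$. ∎

*Proof of Proposition 2.3.* Let $\operatorname{dens}(S)\ge\varepsilon$. Lemma 4.1(i), with $q=b^m$, gives $y$ such that $\nu_y(T^{L_1}S)\ge\varepsilon/2$. Apply Lemma 4.2 repeatedly. Its first alternative can occur at most $1/\eta$ times in succession, so the second eventually occurs. ∎

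## 5. Proof of Theorem 2.1

**Step 1: preparing the maps.** Let $B=\{f>0\}\cap\operatorname{supp}\mu$ and $B_i=\kappa_i^{-1}(B+\langle v^*,e_i\rangle)$. Choose a Lebesgue density point $x_0=\sum_n\langle v^*,d_n\rangle b^{-n}$ of $B$, and let $w_0=d_1\cdots d_n$.

The set $(T^*_{w_0})^{-1}B_i$ has Lebesgue measure $b^{-n}\operatorname{Leb}(B_i)$ and lies within $O(b^{-n})$ of $x_0$. For large $n$, it therefore meets $B$ in a set of positive measure, for every $i$. Fix such a word $w_0$, and put
$$g_i(x)=\kappa_iT_{w_0}x-\langle v,e_i\rangle.$$
Let $g_i^*$ be the same map for $v=v^*$.

By the choice of $w_0$, the measures $\mu$ and $E\mapsto\mu(g_i^*E)$ are not mutually singular. So there is $c>0$ such that
$$\mu(\mathbb R\setminus E)+\mu(g_i^*E)\ge c\qquad\text{for all Borel }E\text{ and all }i.\tag{12}$$

Now let $\varepsilon$ be small, and take $v,\delta$ from Proposition 2.3. Neither $c$ nor the slopes of the $g_i$ depend on $\varepsilon$.

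**Step 2: most single points have large images.** Let
$$G=\{x:\operatorname{dens}(T^n\{x\})>1-\varepsilon\text{ for some }n\ge1\}.$$
By (G1), $G$ is open. We claim that $\operatorname{dens}(\mathbb R\setminus G)\le\varepsilon$.

Call $S$ *large* if $\operatorname{dens}(T^nS)\ge\varepsilon$ for some $n\ge0$. If $S'\cup S''$ is large, Proposition 2.3 gives $n$ with
$$\operatorname{dens}(T^nS')+\operatorname{dens}(T^nS'')>1-\varepsilon>2\varepsilon.$$
So $S'$ or $S''$ is large. By induction, every finite large set contains a large singleton. By Proposition 2.3 again, that point lies in $G$.

The measures $\mu_\Lambda$ have finite support. So if $\operatorname{dens}(\mathbb R\setminus G)>\varepsilon$, then $\mathbb R\setminus G$ would contain a finite large set, which is impossible. This proves the claim.

**Step 3: the compact set.** For a grid $\Lambda$ of step $\delta$, let $F=G\cap\operatorname{supp}\mu_\Lambda$. This is a finite set with $\mu_\Lambda(F)\ge1-\varepsilon$. Choose $r>0$ so that $F+[-r,r]\subset G$ and $\mu_{\Lambda+u}(F+u)\ge1-2\varepsilon$ whenever $|u|<r$.

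The grids of step $\delta$ form a circle, so finitely many of the families $\{\Lambda+u:|u|<r\}$ cover them all. Let $R$ be the union of the corresponding sets $F+[-r,r]$. Then $R\subset G$ is nonempty and compact, and $Y=\mathbb R\setminus\operatorname{int}R$ satisfies $\operatorname{dens}(Y)\le2\varepsilon$.

**Step 4: returning to $R$.** Fix $i$, and write the slope of $g_i$ as $p/q$ with $p,q\in\mathbb N$.

A grid of step $p\delta$ is one of the $p$ subgrids of a grid of step $\delta$. By (G2), it gives $Y$ mass at most $p(2\varepsilon+O((p\delta)^\gamma))=O(\varepsilon^\gamma)$. A grid of step $p\delta/q$ is a union of $q$ grids of step $p\delta$. By (G2) again,
$$\mu_{\Lambda'}(Y)=O(\varepsilon^\gamma)\quad\text{for every grid }\Lambda'\text{ of step }p\delta/q.\tag{13}$$

Let $x\in R$. Choose $n\ge1$ and a grid $\Lambda$ of step $\delta$ such that $S=T^n\{x\}$ has $\mu_\Lambda(S)>1-\varepsilon$. Put $E=(S\cap\Lambda)+[0,\delta)$, so that $\mu(\mathbb R\setminus E)<\varepsilon$.

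Suppose that $g_iS\subset Y$. Then $\mu(g_iE)=\mu_{g_i\Lambda}(g_iS)=O(\varepsilon^\gamma)$ by (13). The set $g_i^*E$ is a translate of $g_iE$ by $O(\varepsilon)$, so $\mu(g_i^*E)=O(\varepsilon^\gamma)$ as well. For small $\varepsilon$ this contradicts (12).

Hence $g_i(T_wx)\in\operatorname{int}R$ for some word $w$ of length $n$. The word $ww_0$ is as required. ∎

## 6. Projections and sets of subsums

Let $(f_i)$ be a finite system of invertible affine contractions of $\mathbb R$. Call a nonempty compact set $R$ *recurrent* if it is covered by the sets $f(\operatorname{int}R)$, where $f$ runs over the nonempty compositions of the $f_i$.

By compactness, finitely many compositions suffice, and $R$ remains recurrent for all nearby systems. The maximal distance from a point of $R$ to the attractor is at most a factor less than one times itself, so it is zero. Thus $R$, which has interior, lies in the attractor of every nearby system.

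**Proposition 6.1.** *In the setting of Theorem C, the system $x\mapsto(x+\langle v,d\rangle)/b$, $d\in D$, has a recurrent set for a dense set of $v\in\mathbb R^n$.*

*Proof.* By the Marstrand–Mattila projection theorem [Ma, Chapter 9], $\dim\Pi X=\min(2,\dim X)>1$ for almost every linear map $\Pi:\mathbb R^n\to\mathbb R^2$. Choose such a $\Pi$ whose first row is close to a prescribed vector.

For some $k$, there is a set $W$ of more than $b^k$ words of length $k$ such that the points $\Pi[w]$, $w\in W$, are at mutual distances greater than $\operatorname{diam}\Pi X$. Otherwise
$$\Pi X=\bigcup_{|w|=k}b^{-k}(\Pi[w]+\Pi X)$$
could be covered by $b^k$ balls of radius $O(b^{-k})$ for every $k$, and would have dimension at most one.

This separation is an open condition on $\Pi$, so we may take $\Pi$ rational. The maps $x\mapsto b^{-k}(x+\Pi[w])$, $w\in W$, send $\Pi X$ to pairwise disjoint subsets of itself. Hence the digit set $\{\Pi[w]:w\in W\}$ is free in base $b^k$.

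Theorem 2.1, with $(\kappa,e)=(1,0)$, gives a recurrent set for some $v'\in\mathbb R^2$ arbitrarily close to $(1,0)$. The same set is recurrent for the original system with $v=\Pi^{\mathsf T}v'$. ∎

Theorem C follows at once.

*Proof of Corollary D.* For $D=\{0,1\}^m$ we have $E(\mathbf k;1/b)=\langle\mathbf k,X\rangle$ and $\dim X=m\log2/\log b$. If $2^m<b$, the set has measure zero. If $2^m>b$, it contains an interval for an open and dense set of $\mathbf k$, by Theorem C.

We now use two classical facts about a convergent series with terms $x_1\ge x_2\ge\dots>0$; see [GP, Section 1].

- By the Guthrie–Nymann theorem, its set of subsums is a Cantor set, a Cantorval, or a finite union of intervals.
- By Kakeya's theorem, the last case occurs exactly when $x_n\le\sum_{i>n}x_i$ for all large $n$.

Passing from $\mathbf k$ to $\hat{\mathbf k}$ adds or removes only finitely many terms. So Kakeya's condition holds exactly when (1) fails. ∎

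## 7. Subsystems with an integer base, and Theorem B

For $\mathbf r\in(0,1)^k$ and $\mathbf n\in\mathbb Z^k$, write $\mathbf r^{\mathbf n}=\prod r_i^{n_i}$. Let $H=\{2^x3^y:x,y\in\mathbb Z\}$.

**Lemma 7.1.** *Let $\mathbf n_1,\dots,\mathbf n_p\in\mathbb Z_{\ge0}^k\setminus\{0\}$ span a space of dimension at least two. Let $\mathbf r_0\in(0,1)^k$ and $s>0$ satisfy $\sum_a(\mathbf r_0^{\mathbf n_a})^s>1$. Then there are $\mathbf r\in H^k$ arbitrarily close to $\mathbf r_0$, positive even integers $m_1,\dots,m_p$, and a power $b\geq 2$ of $2$, such that*
$$\mathbf r^{\sum_am_a\mathbf n_a}=\frac1b,\qquad\frac{(m_1+\dots+m_p)!}{m_1!\cdots m_p!}>b^s.\tag{14}$$

*Proof.* For positive probability vectors $\pi$, put
$$\Psi(\pi,\mathbf r)=\sum_a\pi_a\big(-\log\pi_a+s\log\mathbf r^{\mathbf n_a}\big).$$
Take $\pi_a$ proportional to $(\mathbf r_0^{\mathbf n_a})^s$. Then $\Psi(\pi,\mathbf r_0)=\log\sum_a(\mathbf r_0^{\mathbf n_a})^s>0$. So $\Psi>0$ near $(\pi,\mathbf r_0)$.

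Choose $\mathbf z\in\mathbb R^k$ orthogonal to $\sum\pi_a\mathbf n_a$ but not to all the $\mathbf n_a$. Fix a small neighbourhood of $\mathbf r_0$. Since $\log_23$ is irrational, the integers $y$ for which some $2^x3^y$ lies in a given open subinterval of $(0,1)$ have bounded gaps. So for every large $\lambda$, the neighbourhood contains a point $\mathbf r=(2^{x_i}3^{y_i})_i$ with $\mathbf y=\lambda\mathbf z+O(1)$.

As $\lambda\to\infty$, the rational hyperplanes
$$\Big\{\xi\in\mathbb R^p:\sum_a\xi_a\langle\mathbf y,\mathbf n_a\rangle=0\Big\}$$
converge to a hyperplane containing $\pi$. For large $\lambda$, the hyperplane therefore contains a positive rational probability vector $\pi'$ with $\Psi(\pi',\mathbf r)>0$.

Put $m_a=M\pi'_a$, where $M$ is large and makes all these numbers even integers. The exponent of 3 in $\mathbf r^{\sum m_a\mathbf n_a}$ is zero, which gives the equality in (14). By Stirling's formula, the multinomial coefficient divided by $b^s$ equals $\exp(M\Psi(\pi',\mathbf r)+o(M))$. This exceeds 1. ∎

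Note that (14) remains true when $(m_a)$ and $b$ are replaced by $(nm_a)$ and $b^n$, for any $n\in\mathbb N$.

*Proof of Theorem B.* Write $f_i(x)=r_ix+a_i$. We show that every nonempty open set of systems contains a nonempty open subset on which the attractor has interior.

Suppose first that it contains a system with $|r_i|+|r_j|>1$ for some $i\ne j$. Perturb so that $f_i$ and $f_j$ have distinct fixed points, and let $I$ be the convex hull of the attractor of these two maps. One of the subintervals $f_iI,f_jI$ contains the left endpoint of $I$, and the other contains the right endpoint. Their total length exceeds $|I|$, so they cover $I$. Hence the attractor contains $I$. The conditions used are open.

Otherwise we may start from a system with $|r_i|+|r_j|<1$ for all $i\ne j$. Apply Lemma 7.1 to $(|r_i|)_i$, with $s=1$ and the standard basis vectors. After a small perturbation, the $r_i$ are rational, and more than $b$ words of a common length give compositions with ratio $+1/b$.

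Lift the system to $\mathbb R^k$ by $F_i(x)=r_ix+\mathbf e_i$, where $\mathbf e_i$ is the $i$th basis vector. Use the norm $\sum_i(1-|r_i|)|x_i|$. Each $F_i$ maps the closed unit ball into itself. The images are disjoint, because $2-|r_i|-|r_j|>|r_i|+|r_j|$.

The chosen words thus define a strongly separated system in $\mathbb R^k$ with ratio $1/b$ and rational digits. Its attractor has dimension greater than one. We also have $\langle\mathbf a,F_ix\rangle=f_i(\langle\mathbf a,x\rangle)$ for $\mathbf a=(a_1,\dots,a_k)$. By Proposition 6.1, the system $(f_i)$ has a recurrent set after an arbitrarily small change of $\mathbf a$. Recurrence is an open condition. ∎

## 8. Proof of Theorem A

There is one new difficulty. When the ratios are perturbed, the relative scale of the two Cantor sets drifts under renormalization. We use the pairs $(\kappa_i,e_i)$ of Theorem 2.1 to correct this drift.

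### 8.1. Coordinates and loops

The ratios $\mathbf r=(r_i)$, the $k-1$ gap lengths, and $\min I_1$ are local coordinates on the affine Cantor sets of a given type. To see this, note that the vector $\boldsymbol\lambda$ of lengths $|I_i|$ satisfies $\boldsymbol\lambda=B\boldsymbol\lambda+\mathbf c$. Here $B_{ij}=r_i1_{i\to j}$, and $c_i$ is $r_i$ times the total length of the gaps in $J_i$.

The matrix $B$ is irreducible and $\mathbf c\ge0$ is nonzero. So $B$ has spectral radius less than one, and $\boldsymbol\lambda=(1-B)^{-1}\mathbf c$. This formula also shows that rational coordinates give maps $\phi_i$ with rational coefficients.

A *loop* is a nonempty word $u=i_1\cdots i_n$ with $i_1=1$ and $i_1\to\dots\to i_n\to1$. Write
$$\phi_u(x)=\phi_{i_1}\circ\dots\circ\phi_{i_n}(x)=\rho_ux+c_u.$$
Then $\phi_uK_1\subset K_1$. We have $|\rho_u|=\mathbf r^{\mathbf n(u)}$, where the *count vector* $\mathbf n(u)$ records how often each letter occurs. Distinct loops of equal length have disjoint images $\phi_uI_1$.

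**Lemma 8.1.** *Let $0<s<\dim K$. For some $n$, the loops of length $n$ satisfy $\sum|\rho_u|^s>1$, and their count vectors span a space of dimension at least two.*

*Proof.* By [MW], $\dim K$ is the exponent $s$ at which the primitive matrix $B_s=(r_i^s1_{i\to j})$ has spectral radius one. So for $s<\dim K$ we have $\sum_{|u|=n}|\rho_u|^s=(B_s^n)_{11}\to\infty$.

By aperiodicity, some simple cycle has length different from $k$, and so omits a vertex. Take a loop that visits every vertex, and a second loop obtained by inserting this cycle into it. Their count vectors are linearly independent. Let $n$ be a large common multiple of their lengths. ∎

### 8.2. Renormalization

Primes refer to $K'$. For a pair of loops, define
$$\mathcal T_{u,u'}(t,x)=\Big(t\,\frac{\rho'_{u'}}{\rho_u},\ \frac{x-c_u-tc'_{u'}}{\rho_u}\Big).$$
Then $\mathcal T_{u_1u_2,u_1'u_2'}=\mathcal T_{u_2,u_2'}\circ\mathcal T_{u_1,u_1'}$.

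Following [MY], call a nonempty compact set $\mathcal R\subset\mathbb R^2$ *recurrent* if each of its points is sent into $\operatorname{int}\mathcal R$ by some $\mathcal T_{u,u'}$. By compactness, this property persists under small perturbations of $(K,K')$.

If $\mathcal T_{u,u'}(t,x)=(t_1,x_1)$, then
$$\operatorname{dist}(x,K_1+tK_1')\le|\rho_u|\operatorname{dist}(x_1,K_1+t_1K_1').$$
Taking the supremum over a recurrent set $\mathcal R$, we obtain
$$x\in K_1+tK_1'\qquad\text{for all }(t,x)\in\mathcal R.\tag{15}$$

**Proposition 8.2.** *Every pair with $\dim K+\dim K'>1$ can be approximated by pairs of the same types that have a recurrent set contained in $\{t>0\}$. The same holds for $\{t<0\}$.*

*Proof.* **Step 1: a subsystem with integer base.** Choose $0<s<\dim K$ and $0<s'<\dim K'$ with $s+s'=1$. Let $u_1,\dots,u_p$ and $u'_1,\dots,u'_{p'}$ be the loops given by Lemma 8.1, with count vectors $\mathbf n_a$ and $\mathbf n'_a$.

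Apply Lemma 7.1 to both families. After a small perturbation, all the ratios $r_i,r'_i$ lie in $H$ and all coordinates are rational. Also (14) holds with multiplicities $(m_a)$ and $(m'_a)$ respectively. By passing to multiples, we may take the same $b$ for both. Call the resulting pair the *base pair*.

Let $W$ be the set of concatenations that use each $u_a$ exactly $m_a$ times, and define $W'$ likewise. The multiplicities are even, so all these loops have ratio $+1/b$. Put
$$D=\{(bc_u,bc'_{u'}):u\in W,\ u'\in W'\}\subset\mathbb Q^2.$$
Distinct loops of equal length have disjoint images. Hence $D$ is free and $|D|=|W||W'|>b$.

A word $w$ over $D$ corresponds to a pair of loops. Its count vector in $\mathbb Z^{k+k'}$ is $|w|\,\mathbf N$, where
$$\mathbf N=\Big(\sum m_a\mathbf n_a,\ \sum m'_a\mathbf n'_a\Big).$$
At the base pair, its renormalization map is $(t,x)\mapsto(t,T_wx)$, where $T_w$ is defined by $v=(1,t)$.

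**Step 2: two further pairs of loops.** Let $\Gamma\subset\mathbb Z^{k+k'}$ be the group generated by the vectors $(\mathbf n_a,0)$ and $(0,\mathbf n'_a)$. Its rank is at least four. Consider the homomorphism
$$\chi(\mathbf n,\mathbf n')=(\mathbf r')^{\mathbf n'}/\mathbf r^{\mathbf n}.$$
At the base pair, $\chi$ maps $\Gamma$ into the group $H$, which has rank two. So its kernel in $\Gamma$ has rank at least two. The kernel contains $\mathbf N$. Choose in it a vector $\mathbf A$ linearly independent of $\mathbf N$.

For a large integer $M$, both vectors $M\mathbf N\pm2\mathbf A$ are combinations of the generators of $\Gamma$ with positive even coefficients. So they are the count vectors of pairs of loops $(u_\pm,u'_\pm)$ with positive ratios. At the base pair the two ratios in each pair are equal, and therefore
$$\mathcal T_{u_\pm,u'_\pm}(t,x)=\big(t,\ \kappa_\pm x-\langle(1,t),e_\pm\rangle\big)$$
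for some $\kappa_\pm\in\mathbb Q_{>0}$ and $e_\pm\in\mathbb Q^2$.

**Step 3: applying the key theorem.** Apply Theorem 2.1 to $D$ and the pairs $(\kappa_\pm,e_\pm)$. Its conclusion is preserved when $v$ and $R$ are scaled together. So we obtain a compact set $R$ for some $v=(1,t_0)$, where $t_0$ has the prescribed sign.

By compactness of $R$, there are finite families $\mathcal F_+$ and $\mathcal F_-$ of pairs of loops with the following properties.

- The members of $\mathcal F_\pm$ have positive ratios and count vectors in $\mathbb Z\mathbf N\pm2\mathbf A$.
- For each $x\in R$, each of the two families has a member whose renormalization map sends $(t_0,x)$ to a point with second coordinate in $\operatorname{int}R$.

By compactness again, there is $\theta_0>0$ such that the second property still holds with $t_0$ replaced by $t_0e^\theta$, $|\theta|\le\theta_0$, and for all pairs close enough to the base pair.

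**Step 4: recurrence in the scale.** The functions $\log\chi(\mathbf N)$ and $\log\chi(2\mathbf A)$ are independent linear forms in the numbers $\log r_i$ and $\log r_i'$. Both vanish at the base pair. So there are arbitrarily close pairs with
$$\chi(\mathbf N)=1,\qquad\chi(2\mathbf A)=e^{\theta_1},\qquad0<\theta_1<\theta_0.$$
For such a pair, the members of $\mathcal F_\pm$ multiply $t$ by $e^{\pm\theta_1}$. The set
$$\mathcal R=\{t_0e^\theta:|\theta|\le\theta_0\}\times R$$
is then recurrent: use $\mathcal F_+$ when $\theta\le0$, and $\mathcal F_-$ when $\theta>0$. ∎

### 8.3. Conclusion

It suffices to find, inside any nonempty open set of pairs with $\dim K+\dim K'>1$, a nonempty open subset on which both assertions of Theorem A hold.

Apply Proposition 8.2 once for each sign, and use (15) and the persistence of recurrent sets. We obtain a nonempty open subset $\mathcal O$, open intervals $\Theta_+\subset(0,\infty)$ and $\Theta_-\subset(-\infty,0)$, and intervals $X_\pm$, such that
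$$X_\pm\subset K_1+tK_1'\qquad\text{for all }(K,K')\in\mathcal O,\ t\in\Theta_\pm.\tag{16}$$

**All values of $t$.** Fix loops $u,u'$ with positive ratios, and put $\alpha=-\log\rho_u$ and $\alpha'=-\log\rho'_{u'}$. Choose a pair in $\mathcal O$ for which $\alpha/\alpha'$ is irrational. Then $\{n\alpha-n'\alpha':n,n'\ge0\}$ is dense in $\mathbb R$. Hence
$$\text{for every }t\ne0\text{ there are }n,n'\ge0\text{ with }te^{n\alpha-n'\alpha'}\in\Theta_+\cup\Theta_-.\tag{17}$$

Property (17) holds on a neighbourhood $\mathcal O'\subset\mathcal O$ of this pair. Indeed, fix a compact interval of length $2(\alpha+\alpha')$. Finitely many $(n,n')$ suffice when $\log|t|$ lies in this interval, and they still suffice after a small perturbation. Any real number can be moved into the interval by adding a nonnegative integer multiple of $\alpha$ or of $-\alpha'$.

Let $(K,K')\in\mathcal O'$ and $t\ne0$, and take $n,n'$ from (17). The set $K_1+tK_1'$ contains $\phi_u^nK_1+t(\phi'_{u'})^{n'}K_1'$. This is an affine image of $K_1+te^{n\alpha-n'\alpha'}K_1'$, under a map that depends continuously on $(K,K',t)$. By (16), $K_1+tK_1'$ contains an interval that persists under small changes of $(K,K',t)$. This proves assertion 1.

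**The interior and the boundary.** Fix $(K,K')\in\mathcal O'$ and $t\ne0$. Let $z=x+tx'$ with $x\in K$ and $x'\in K'$, and let $\varrho>0$ be small.

The graph is strongly connected, so $K\cap[x-\varrho,x+\varrho]$ contains an affine copy of $K_1$ whose ratio is comparable to $\varrho$ in absolute value. The same holds for $K'$. Therefore $K+tK'$ contains, within distance $(1+|t|)\varrho$ of $z$, a copy of $K_1+t'K_1'$ at a scale comparable to $\varrho$. Here $t'$ lies in a fixed compact subset of $\mathbb R\setminus\{0\}$.

By persistence and compactness, these sets $K_1+t'K_1'$ contain intervals of a uniform length. So $K+tK'$ contains an interval of length $c\varrho$ within distance $(1+|t|)\varrho$ of $z$, with $c>0$ independent of $z$ and $\varrho$.

It follows that $K+tK'$ is the closure of its interior and that its boundary is uniformly porous. Uniformly porous subsets of $\mathbb R$ have dimension less than one [Ma, Chapter 11]. This proves assertion 2. ∎
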